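\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mR}{{\mathcal R}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mB}{{\mathcal B}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\mm}{{\mathsf m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\dom}{\mathsf D}
\newcommand{\ran}{\mathsf R}
\newcommand{\nul}{\mathsf N}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bb}[1]{[\![#1]\!]}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[The quadratic estimate for $BD$]
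{On the quadratic estimate for $BD$ in every order, and without coercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the quadratic estimate for $BD$ when $D$ is a self-adjoint homogeneous
Fourier multiplier of constant rank and of any positive order, and $B$ is a
multiplication operator accretive on its range. No off-diagonal hypothesis is
made, which answers a question of Auscher, Axelsson and McIntosh. We then drop the
constant rank condition. For an injective first order system in the plane, the
estimate holds for all $B$ if and only if the eigenvalues of the symbol have only
simple zeros.
\end{abstract}
\maketitle

\section{Introduction}

We have two aims. The first is to establish the quadratic estimate of Auscher,
Axelsson and McIntosh \cite{AAM} in every order, with no off-diagonal hypothesis.
The second is to find out what becomes of it when $D$ is not coercive.

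\begin{thm}\label{th:main}
Let $D,B$ be operators on $\mH=L^2(\R^n,\C^m)$ satisfying {\rm (A1--4)} below. Then
\begin{equation}\label{eq:QE}
\int_0^\infty\|tBD(I+t^2BDBD)^{-1}u\|^2\,\frac{dt}t\lesssim\|u\|^2,
\qquad u\in\mH .
\end{equation}
\end{thm}

We write $\dom,\ran,\nul$ for domain, range and null space. The hypotheses are
these.
\begin{itemize}
\item[(A1)] $D$ is a Fourier multiplier whose symbol $D(\xi)$ is Hermitian, smooth
for $\xi\ne0$, and positively homogeneous of some real degree $k>0$.
\item[(A2)] The rank of $D(\xi)$ is the same for all $\xi\neq0$.
\item[(A3)] $B$ is bounded, and $\re(Bf,f)\ge\delta\|f\|^2$ for $f\in\ran(D)$,
where $\delta>0$.
\item[(A4)] $B$ is multiplication by a matrix-valued function.
\end{itemize}
The constant in \eqref{eq:QE} depends on $D$, $\|B\|$ and $\delta$.

In \cite[Theorem 1.1]{AAM}, $D$ is a differential operator, and (A2) appears as the
equivalent coercivity condition $\|\nabla^ku\|\lesssim\|Du\|$ on
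$\dom(D)\cap\overline{\ran(D)}$. In place of (A4), it is assumed that
$X_t=t^kBD(I+t^{2k}BDBD)^{-1}$ has, for every $N$, \emph{decay of order $N$}:
\begin{equation}\label{eq:OD}
\|\one_EX_t\one_F\|\lesssim(1+\dist(E,F)/t)^{-N},\qquad t>0,\quad
E,F\subset\R^n\text{ closed}.
\end{equation}
That paper verifies \eqref{eq:OD} for $k=1$ and for systems in divergence form. It
leaves open whether (A4) is enough, when $k>1$, for $\sgn(BD)$ to be bounded.
Theorem~\ref{th:main} shows that it is. It also covers nonlocal $D$, and so contains
the recent square root estimates for the generalised Stokes operator \cite{HT} and
for fractional elliptic operators \cite{Ha}.

One would next like to remove (A2). This is impossible in general, yet (A2) is not
necessary either. Let
\begin{equation}\label{eq:planar}
D=-i(A_1\partial_1+A_2\partial_2)\quad\text{on }\R^2,\qquad A_1,A_2\text{ Hermitian}.
\end{equation}
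By Rellich's theorem \cite[Section II.6]{Ka}, the eigenvalues and eigenvectors of
$D(\cos\theta,\sin\theta)$ can be chosen analytic in $\theta\in\R$. We call these
eigenvalues the \emph{branches} of $D$. Condition (A2) says that each branch either
vanishes identically or has no zero.

\begin{thm}\label{th:plane}
Let $D$ be as in \eqref{eq:planar}.
\begin{itemize}
\item[(i)] If some branch has a zero of finite order at least two, then for every
$\epsilon>0$ there is a scalar function $B$ with $\|B-1\|_\infty\le\epsilon$ for
which \eqref{eq:QE} fails.
\item[(ii)] If all zeros of the branches are simple, then \eqref{eq:QE} holds for
every $B$ satisfying {\rm (A3,4)}.
\end{itemize}
In particular, when $D$ is injective, \eqref{eq:QE} holds for all such $B$ if and
only if all zeros of the branches are simple.
\end{thm}

Thus, of the two operators
$$
-i\begin{bmatrix}\partial_1&0\\0&\partial_2\end{bmatrix},\qquad
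-i\begin{bmatrix}\partial_2&\partial_1\\ \partial_1&0\end{bmatrix},
$$
neither of which is coercive, the first satisfies the estimate for all $B$ and the
second does not. Powers of the second show that (A2) cannot be deleted from
Theorem~\ref{th:main} for any $n\ge2$ and any integer $k\ge1$. We do not obtain a
classification for $n\ge3$ or for $k\ne1$. Nor do we decide the planar first order
systems in which one branch vanishes identically, another has a zero, and (i) does
not apply.

By \cite[Proposition 1.2]{AAM}, if $D$ is self-adjoint, (A3) holds, and
\eqref{eq:QE} holds for both $B$ and $B^*$, then $\sgn(BD)$ is bounded, and
invertible on $\overline{\ran(BD)}$. Since (A3,4) pass to $B^*$, we get the
following.

\begin{cor}\label{cor:sgn}
Under the hypotheses of Theorem~\ref{th:main} or of Theorem~\ref{th:plane}(ii),
$\sgn(BD)$ is bounded on $\mH$ and invertible on $\overline{\ran(BD)}$.
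\end{cor}

Section~\ref{sec:K} gives applications. The theorems are proved in
Sections~\ref{sec:main}--\ref{sec:suff}, and the sources of the ideas are discussed
in Section~\ref{sec:hist}. Section~\ref{sec:OD} supplies the off-diagonal bounds,
and shows in particular that \eqref{eq:OD} is automatic for differential operators
under (A1--4).

\section{Square roots}\label{sec:K}

Let $\Gamma$ be a matrix-valued Fourier multiplier, and $A(x)$ a bounded matrix with
$\re(A\Gamma u,\Gamma u)\ge\delta\|\Gamma u\|^2$. Put $L=\Gamma^*A\Gamma$ and, as in
\cite[Section 2.1]{AAM},
$$
D=\begin{bmatrix}0&\Gamma^*\\ \Gamma&0\end{bmatrix},\qquad
B=\begin{bmatrix}I&0\\0&A\end{bmatrix}.
$$
The first diagonal entry of $(BD)^2$ is $L$, and $\sqrt{(BD)^2}=\sgn(BD)BD$. So
whenever Corollary~\ref{cor:sgn} applies,
$$
\dom(\sqrt L)=\dom(\Gamma),\qquad \|\sqrt Lu\|\approx\|\Gamma u\| .
$$

\subsection{Constant rank}
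Theorem~\ref{th:main} gives this for every $\Gamma$ with a smooth homogeneous symbol
of positive degree and constant rank. The choice $\Gamma=\nabla|\nabla|^{k-1}$, for
scalar $u$, $0<k<1$ and pointwise accretive $A$, is the estimate of \cite{Ha}. Here
systems, G\aa rding's inequality and all $k>0$ are allowed. The choice
$\Gamma=\nabla\mathbb P$, with $\mathbb P$ the Leray projection, gives the estimate
of \cite{HT}, with G\aa rding's inequality required on divergence free fields only.

\subsection{Directional derivatives}
Let $w_1,\dots,w_N\in\R^2$ be nonzero, and
$\Gamma u=(\partial_{w_1}u_1,\dots,\partial_{w_N}u_N)$. The branches are
$\pm w_j\cdot(\cos\theta,\sin\theta)$. Theorem~\ref{th:plane}(ii) therefore gives
$\|\sqrt Lu\|\approx\sum_j\|\partial_{w_j}u_j\|$ for the non-elliptic system
$(Lu)_i=-\sum_j\partial_{w_i}(A_{ij}\partial_{w_j}u_j)$.

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

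\subsection{Functional calculus}
Assume only (A1) and (A3) for now. Let $\mR=\overline{\ran(D)}$, let $\Pi$ be the
orthogonal projection onto $\mR$, and let $T=\Pi B|_{\mR}$. Then $T$ is strictly
accretive, hence invertible, and $DB=DT$ on $\mR$. By
\cite[Propositions 3.1 and 6.1]{AAM}, $BD$ and $DB$ are bisectorial, and
$\mH=\nul(D)\oplus B\mR$ topologically. So the operators
$$
R_s=(I+isDB)^{-1},\qquad P_s=\tfrac12(R_{-s}+R_s),\qquad
Q_s=\tfrac1{2i}(R_{-s}-R_s)=sDBP_s
$$
are uniformly bounded, and they preserve $\mR$. Write
$\tn{g_t}^2=\int_0^\infty\|g_t\|^2\,dt/t$. Since $sBD(I+s^2BDBD)^{-1}B=BQ_s$ and
$\|Bf\|\approx\|f\|$ on $\mR$, the estimate \eqref{eq:QE} is equivalent to
\begin{equation}\label{eq:QE2}
\tn{Q_{t^k}f}\lesssim\|f\|,\qquad f\in\mR .
\end{equation}

\subsection{Changing the order}
Let $\Lambda\ge0$ be a self-adjoint operator in $\mR$ with
$\dom(\Lambda^k)=\dom(D)\cap\mR$ and $\|\Lambda^ku\|\approx\|Du\|$. By duality,
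$\|D^{-1}g\|\approx\|\Lambda^{-k}g\|$ on $\mR$. The operators
$Q_ssD=(I-P_s)T^{-1}$ and $Q_sT^{-1}=P_ssD$ are uniformly bounded on $\mR$.
Splitting $g$, or $Tg$, according to $t\Lambda\le1$ and $t\Lambda>1$ thus gives
\begin{equation}\label{eq:two}
\|Q_{t^k}g\|\lesssim\|\min(1,(t\Lambda)^{-k})g\|,\qquad
\|Q_{t^k}g\|\lesssim\|\min(1,(t\Lambda)^{k})Tg\|,\qquad g\in\mR .
\end{equation}

\begin{lem}\label{lem:crit}
For $f\in\mR$ and a measurable family $(u_t)_{t>0}$ in $\mR$, put
$$
e(t)=\|\one_{(1,\infty)}(t\Lambda)Tu_t\|+\|\one_{[0,2]}(t\Lambda)(f-u_t)\| .
$$
Then $\tn{Q_{t^k}f}\approx\inf\|e\|_{L^2(dt/t)}$, the infimum being over all such
families.
\end{lem}

\begin{proof}
For $u_t=P_{t^k}f$ we have $t^kDTu_t=Q_{t^k}f$ and $f-u_t=t^kDTQ_{t^k}f$. Hence
$e(t)\lesssim\|Q_{t^k}f\|$.

Now take any family, and let $g=u_t-u_{t/2}$. Both
$\|\one_{(2,\infty)}(t\Lambda)Tg\|$ and $\|\one_{[0,2]}(t\Lambda)g\|$ are at most
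$e(t)+e(t/2)$. Splitting $(Tg,g)$ by these two projections and using accretivity, we
find $\|g\|\lesssim e(t)+e(t/2)$. Comparing $u_t$ with $u_{2^{-i}t}$ and with
$u_{2^it}$ then yields, for $i\ge0$,
$$
\|\one_{[0,2^{i+1}]}(t\Lambda)(f-u_t)\|+\|\one_{(2^{-i},\infty)}(t\Lambda)Tu_t\|
\lesssim\sum_{|j|\le i}e(2^jt).
$$
Apply the first bound of \eqref{eq:two} to $f-u_t$ and the second to $u_t$. This
gives $\|Q_{t^k}f\|\lesssim\sum_{j}2^{-k|j|}e(2^jt)$, and Minkowski's inequality
finishes the proof.
\end{proof}

Under (A2) we may take $\Lambda=|\nabla|$. The function $e$ then involves $D$ only
through $\mR$. In particular the validity of \eqref{eq:QE} does not depend on the
order.

\subsection{The T(b) argument}
The next statement does not use (A4). The family $\Theta_t$ in it is the one to
which off-diagonal decay is applied in \cite[Section 3.2]{AAM}.

\begin{prop}\label{prop:Tb}
There is $N_0=N_0(n)$ such that \eqref{eq:QE} holds whenever {\rm (A1--3)} hold and
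$\Theta_t=BQ_{t^k}$ has decay of order $N_0$.
\end{prop}

\begin{proof}
Let $S_t$ be averaging over the dyadic cubes of side $2^j$, where
$2^{j-1}<t\le2^j$. Let $\Phi_t=\varphi(-it\nabla)$, with $\varphi\in C_c^\infty$
equal to $1$ near $0$. We use the following standard fact
\cite[Lemmas 3.5 and 3.6]{AAM}. If $\Theta_t$ has decay of sufficiently large order
$N_0(n)$, then $\gamma_t(x)w=(\Theta_tw)(x)$, $w\in\C^m$, is well defined and
$\tn{\Theta_t\Phi_tf-\gamma_tS_tf}\lesssim\|f\|$ on $\mH$. By \eqref{eq:two} and
Plancherel's theorem, $\tn{\Theta_t(I-\Phi_t)f}\lesssim\|f\|$ on $\mR$. Hence
\begin{equation}\label{eq:ppa}
\tn{\Theta_tf-\gamma_tS_tf}\lesssim\|f\|,\qquad f\in\mR .
\end{equation}
Functions in $\mR$ take values in the span $\mathcal W$ of the ranges of the
matrices $D(\xi)$. We restrict $\gamma_t(x)$ to $\mathcal W$. By Carleson's lemma it
suffices to show that $\iint_{R(Q_0)}|\gamma_t(x)|^2\,dx\,dt/t\lesssim|Q_0|$ for
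dyadic cubes $Q_0$, where $R(Q)=Q\times(0,l(Q)]$.

The form $w\mapsto|Q|^{-1}\|\Pi(w\one_Q)\|^2$ does not depend on $Q$. It is positive
definite on $\mathcal W$, because $\widehat{\one_Q}\ne0$ almost everywhere. So for
unit $w\in\mathcal W$, a multiple $g$ of $\Pi(w\one_Q)$ satisfies
$(g,w\one_Q)=2|Q|$ and $\|g\|^2\lesssim|Q|$. Put $l=l(Q)$ and
$b=b^{Q,w}=R_{(\epsilon l)^k}g\in\mR$. As $b-g=-i(\epsilon l)^kDBb$,
$$
|(b-g,w\one_Q)|\lesssim\|g\|\,\|\min(1,(\epsilon l|\nabla|)^k)\one_Q\| .
$$
By scaling and dominated convergence we can fix $\epsilon$ so that the left side is
at most $|Q|$, for all $Q$ and $w$. Also
$\|\Theta_tb\|\lesssim t^k\|DBb\|\lesssim(t/l)^k\|g\|$. Together with
\eqref{eq:ppa}, this gives $C_0\ge1$ such that
\begin{equation}\label{eq:test}
\re(b_Q,w)\ge1,\qquad\|b\|^2\le C_0|Q|,\qquad
\iint_{R(Q)}|\gamma_tS_tb|^2\,\frac{dx\,dt}t\le C_0|Q|,
\end{equation}
where $b_Q$ is the mean of $b$ on $Q$.

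Let $K^2=8C_0^2$. Select the maximal dyadic $Q'\subset Q$ with
$\re(b_{Q'},w)<\frac12$ or $|b_{Q'}|>K$. If $G$ is the part of $Q$ outside the
selected cubes of the first kind, then $|Q|\le\frac12|Q|+(C_0|Q||G|)^{1/2}$, so
$|G|\ge|Q|/4C_0$. The cubes of the second kind have total measure at most
$|Q|/8C_0$. Hence the selected cubes fill at most $(1-1/8C_0)|Q|$.

Starting from $Q_0$ and repeating the selection in each selected cube, with its own
test function, we obtain a family $\mathcal F_w$ with
$\sum_{Q\in\mathcal F_w}|Q|\le8C_0|Q_0|$. For $(x,t)\in R(Q_0)$, let $Q$ be the
smallest cube of $\mathcal F_w$ with $(x,t)\in R(Q)$. Then $v_w=S_tb^{Q,w}(x)$
satisfies $\re(v_w,w)\ge\frac12$ and $|v_w|\le K$.

Let $w$ run over a finite $(1/4K)$-net in the unit sphere of $\mathcal W$. Take a
unit vector $e$ with $|\gamma_t(x)e|=|\gamma_t(x)|$, and $w$ in the net within
$1/4K$ of $e$. Then
$|\gamma_t(x)v_w|\ge|\gamma_t(x)|\,|(v_w,e)|\ge\frac14|\gamma_t(x)|$. Therefore
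$$
\iint_{R(Q_0)}|\gamma_t|^2\,\frac{dx\,dt}t
\le16\sum_w\sum_{Q\in\mathcal F_w}\iint_{R(Q)}|\gamma_tS_tb^{Q,w}|^2\,\frac{dx\,dt}t
\lesssim|Q_0|.\qedhere
$$
\end{proof}

To prove Theorem~\ref{th:main}, use Lemma~\ref{lem:crit} to replace $D$ by
$\Pi|\nabla|^k$ with $k=N_0+2$. For this operator, Proposition~\ref{prop:OD} below
provides the decay required in Proposition~\ref{prop:Tb}. \qed

\section{Proof of Theorem~\ref{th:plane}(i)}

The obstruction is an eigenvalue that is nearly constant on large sets of
frequencies. It can be stated in any dimension and order.

\begin{prop}\label{prop:fail}
Let $D$ satisfy {\rm (A1)}, and let $e\in\C^m$ be a unit vector. Suppose that for
each $\lambda>0$ there is a sequence $\xi_\nu\to\infty$ such that, for every
$\eta\in\R^n$, the matrices $D(\xi_\nu+\eta)$ have eigenvectors tending to $e$ with
eigenvalues tending to $\lambda$. Then for each $\epsilon\in(0,1)$, \eqref{eq:QE}
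fails for some scalar $B=1+\mu$ with $\|\mu\|_\infty\le\epsilon$.
\end{prop}

\begin{proof}
Suppose not. Let $p(\lambda)=(1+\lambda^2)^{-1}$ and $q(\lambda)=\lambda p(\lambda)$,
and let $\langle g,e\rangle$ denote the $e$-component of $g$. By Plancherel's theorem
and dominated convergence, for $\psi\in\{p,q\}$ and $g\in\mH$,
\begin{equation}\label{eq:flat}
\sup_{s>0}\big\|\langle\psi(sD)(e^{i\xi_\nu\cdot x}g),e\rangle
-\psi(s\lambda)e^{i\xi_\nu\cdot x}\langle g,e\rangle\big\|_2\to0 .
\end{equation}

\emph{Step 1: a paraproduct.} Let $K(\mu)$ be the best constant in
$\tn{Q_sf}\le K\|f\|$, $f\in\mH$. It is finite, since $DB$ is similar to $BD$. With
$U_s=(I+isD)^{-1}$ we have $R_s=(I+(I-U_s)\mu)^{-1}U_s$, and $\|I-U_s\|\le1$. By the
Neumann series, $R_s$ is analytic in $\mu$, and strongly continuous under pointwise
convergence in the ball $\|\mu\|_\infty\le\epsilon$. By Fatou's lemma, $K$ is lower
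semicontinuous for this convergence. It is also translation invariant.

It follows that $K$ is bounded on the ball. Indeed, if $K(\mu_j)\to\infty$, form
$\mu$ by placing translates of all the functions $\mu_j\one_{|x|<r}$,
$j,r=1,2,\dots$, on disjoint balls. Each $\mu_j$ is a pointwise limit of translates
of $\mu$, so $K(\mu)=\infty$.

The derivative of $Q_s$ at $0$ in the direction $\mu$ is
$q(sD)\mu\,p(sD)-(I-p(sD))\mu\,q(sD)$. The second term satisfies a quadratic
estimate by the spectral theorem. So Cauchy's formula gives
\begin{equation}\label{eq:para}
\tn{q(sD)\mu\,p(sD)f}\lesssim\|\mu\|_\infty\|f\| .
\end{equation}

\emph{Step 2: a maximal inequality.} Take finitely many disjoint sets $E_L$ and
numbers $\lambda_L>0$, with associated sequences $\xi_{L,\nu}$. Insert
$\mu=\sum_L\one_{E_L}e^{i\xi_{L,\nu}\cdot x}$ in \eqref{eq:para} and let
$\nu\to\infty$. By \eqref{eq:flat}, Fatou's lemma, and $q\ge2/5$ on $[1,2]$,
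\begin{equation}\label{eq:max}
\sum_L\int_{1/\lambda_L}^{2/\lambda_L}\int_{E_L}|\langle p(sD)f,e\rangle|^2\,dx\,
\frac{ds}s\lesssim\|f\|^2 ,
\end{equation}
with a constant independent of all these choices.

\emph{Step 3: a tree.} Fix $N$, and then $\theta>0$ very small in terms of $N$. For
dyadic intervals $J\subset[0,1)$ with $|J|\ge2^{-N}$, choose $\lambda_J>0$
increasing with the midpoint of $J$, each ratio of consecutive values being at least
$1/\theta$. Let $E_{[0,1)}$ be the unit cube. Given $E_J$ with $|J|>2^{-N}$, put
$$
f_J=\one_{E_J}e^{i\xi_J\cdot x}e,\qquad
E_{J_+}=\{x\in E_J:\cos(\xi_J\cdot x)>0\},\qquad E_{J_-}=E_J\setminus E_{J_+},
$$
where $J_+$ and $J_-$ are the right and left halves of $J$. By \eqref{eq:flat} and
the Riemann--Lebesgue lemma, we can take $\xi_J$ so far along the sequence for
$\lambda_J$ that
$$
\sup_{s>0}\|\langle p(sD)f_J-p(s\lambda_J)f_J,e\rangle\|_2\le\theta,\qquad
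\int_{E_J}(\cos(\xi_J\cdot x))_+\,dx\ge\tfrac14|E_J|,
$$
and $|(f_J,f_{J'})|\le\theta$ for all $J'$ treated earlier. Then $f=\sum_Jf_J$
satisfies $\|f\|^2\le N+1$.

Let $|L|=2^{-N}$, $x\in E_L$ and $s\lambda_L\in[1,2]$. Only the intervals
$J\supsetneq L$ contribute to $f(x)$. For these, $p(s\lambda_J)$ is $1+O(\theta)$ if
$L\subset J_+$, and $O(\theta)$ if $L\subset J_-$. Hence
$$
\re\sum_Jp(s\lambda_J)\langle f_J(x),e\rangle
=\sum_J\one_{E_J}(x)(\cos(\xi_J\cdot x))_++O(N\theta).
$$
The sum on the right has integral at least $N/4$ over the unit cube. So the left
side of \eqref{eq:max} is $\gtrsim N^2$, a contradiction for large $N$.
\end{proof}

Now let $D$ be as in Theorem~\ref{th:plane}(i). After a rotation, and a change of
the sign of $D$ if needed, $D(\sigma,1)$ has an analytic unit eigenvector
$e(\sigma)$ with eigenvalue $c\sigma^r(1+O(\sigma))$, where $c>0$ and $r\ge2$. Thus,
for $\xi=(\xi',\xi'')$ with $\xi''>0$ and $\xi'/\xi''$ small, $e(\xi'/\xi'')$ is an
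eigenvector of $D(\xi)$ with eigenvalue $c(\xi')^r(\xi'')^{1-r}(1+O(\xi'/\xi''))$.
Proposition~\ref{prop:fail} applies with $e=e(0)$ and
$\xi_\nu=(\nu,(c\nu^r/\lambda)^{1/(r-1)})$. \qed

The proposition applies equally to the powers of such a $D$, and to these operators
acting in the first two variables of $\R^n$.

\section{Proof of Theorem~\ref{th:plane}(ii)}\label{sec:suff}

We shall construct the family $u_t$ of Lemma~\ref{lem:crit} by averaging $B^{-1}$
along the characteristic directions and inverting the average.

\subsection{A normal form}
No branch vanishes identically, so $D$ is injective, $T=B$, and $A=B^{-1}$ is
pointwise strictly accretive. Rotate so that $A_1$ is invertible, call the
coordinates $(\tau,x)$, and let $J=A_1^{-1}A_2$. Since the zeros of the branches are
simple, $\det D$ vanishes at each point of the unit circle to the order
$\dim\ker D(\xi)$. This means that the real eigenvalues $v_1,\dots,v_p$ of $J$ are
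semisimple. So $C^{-1}JC=\diag(J_0,v_1I,\dots,v_pI)$ for some $C$, where $J_0$ has
no real eigenvalue.

Replacing $D$ by $C^*DC$ and $B$ by $C^{-1}B(C^*)^{-1}$ replaces $BD$ by a similar
operator. After this change, $\|Du\|\approx\|\Lambda u\|$ with
$$
\Lambda=\diag(|\nabla|,\,|\partial_\tau+v_1\partial_x|,\dots,
|\partial_\tau+v_p\partial_x|).
$$
We number the blocks $0,\dots,p$; block $0$ may be absent. We add an auxiliary
block $*$ of the same size as block $0$, and pick $v_0,v_*\in\R$ so that all the
slopes $v_\nu$ are distinct. On block $\nu$ we use the coordinates $(\tau,\alpha)$,
where $\alpha=x-v_\nu\tau$ labels the lines of slope $v_\nu$. Then $\Lambda$ is
$|\partial_\tau|$ on blocks $1,\dots,p$, and it is comparable to
$|\partial_\tau|+|\partial_\alpha|$ on block $0$.

Multiplication by a bounded matrix function $a(\tau,x)$, from block $\nu$ to block
$\mu$, becomes the family of operators on $L^2(d\alpha)$
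$$
(a(\tau)g)(\alpha)=a(\tau,\alpha+v_\mu\tau)\,g(\alpha+c\tau),\qquad c=v_\mu-v_\nu .
$$
In particular $A$ becomes a uniformly bounded and accretive family $A(\tau)$.

\subsection{Letters and words}
Let $\phi_t$ be the centred Gaussian density of variance $t^2$. The \emph{heat
extension} of a function or operator family $F(\tau)$ is
$F_{s,t}=\int\phi_t(s-\tau)F(\tau)\,d\tau$. A dot denotes $t\partial_s$, so that
$t\partial_tF=\ddot F$.

If $\mu\ne\nu$, the heat extension $X$ of $a(\tau)$ has kernel
\begin{equation}\label{eq:letter}
X(\alpha,\beta)=a(\alpha,\beta)\,\phi_{|c|t}(\alpha-\beta+cs),
\end{equation}
where $a(\alpha,\beta)$ is the value of $a$ at the point where the lines $\alpha$
and $\beta$ cross. We call $X$ a \emph{letter}, and put $X^\sharp=\dot X/c$. Its
kernel is \eqref{eq:letter} with $\phi_{|c|t}$ replaced by $t\phi'_{|c|t}$.

The heat extension of the diagonal block $A_{\nu\nu}(\tau)$ is multiplication by a
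matrix $d_\nu(s,t,\alpha)$. We set $A_{**}=I$. A \emph{multiplier} is
$\mm=\Phi(d_\nu)$, where $\Phi$ is a smooth matrix-valued function on the convex set
of strictly accretive matrices.

A \emph{word} of length $L\ge0$ is a product $W=\mm_0X_1\mm_1\cdots X_L\mm_L$ with
matching blocks. Words are uniformly bounded on $L^2(\R)$, and products and adjoints
of words are words. For $L\ge1$, $W^\sharp$ is obtained by replacing $X_1$ by
$X_1^\sharp$. Implicit constants may depend on the words involved, of which only
finitely many will be needed.

Fix $f\in\mH$. Inside a product, $f$ stands for the appropriate block of $f_{s,t}$.
For families $g=g_{s,t}(\alpha)$ let
$$
\bb{g}^2=\int_0^\infty\!\!\int_\R\|g_{s,t}\|_{L^2(\R)}^2\,\frac{ds\,dt}t ,
$$
and write $g\equiv g'$ if $\bb{g-g'}\lesssim\|f\|$. Thus $\dot f\equiv0$. Put
$$
\mM(z,t)=t^{-2}\int_{\R^2}(1+|z-z'|/t)^{-3}|f(z')|\,dz' .
$$
Then $\mM(z',t)\le(1+|z-z'|/t)^3\mM(z,t)$, and the nontangential maximal function of
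$\mM$ is dominated by the Hardy--Littlewood maximal function of $f$. We call a family
$g$ on block $\nu$ \emph{tame} if $|g_{s,t}(\alpha)|\lesssim\mM(z,t)$, where
$z=(s,\alpha+v_\nu s)$. By \eqref{eq:letter}, words preserve tameness, and $Wf$ is
tame when $W$ has positive length. Moreover
\begin{equation}\label{eq:mdot}
|\dot d_\nu|\,g\equiv0\quad\text{and}\quad\dot\mm\,g\equiv0,\qquad
\text{if $g$ is tame or $g=Wf$}.
\end{equation}
Indeed, on each line $|\dot d_\nu|^2\,ds\,dt/t$ is a Carleson measure. The
nontangential maximal function of $g$ along the line is dominated by a maximal
function of $f$, which is the one-dimensional one when $W$ has length $0$.

\subsection{A Carleson measure}
The next lemma allows $\sharp$ to travel along a word. This is where two dimensions
are essential.

\begin{lem}\label{lem:move}
If $X,Y$ are letters, $\mm$ is a multiplier and $g$ is tame, then
$X^\sharp\mm Yg\equiv X\mm Y^\sharp g$.
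\end{lem}

\begin{proof}
Let $X$ be as in \eqref{eq:letter},
$Y(\beta,\gamma)=b(\beta,\gamma)\phi_{|c'|t}(\beta-\gamma+c's)$ and
$\mm=\Phi(d_\nu)$. Put $y_1=\alpha+cs$ and $y_2=\gamma-c's$. We have
$$
\phi_{|c|t}(y_1-\beta)\,\phi_{|c'|t}(\beta-y_2)=G_t(\beta-\beta_0)\,H_t(y_1-y_2),
$$
where $G_t,H_t$ are centred Gaussian densities of width proportional to $t$, and
$\beta_0$ is a fixed convex combination of $y_1$ and $y_2$. Differentiating this
identity in $\beta$, we see that $X\mm Y^\sharp-X^\sharp\mm Y$ has kernel
$H_t(y_1-y_2)\,\kappa$, with
$$
\kappa=\int a(\alpha,\beta)\,\mm(\beta)\,b(\beta,\gamma)\,tG_t'(\beta-\beta_0)\,d\beta .
$$
The points of $\R^2$ attached to $(s,\alpha)$ and $(s,\gamma)$ are at distance
$|y_1-y_2|$. So tameness and the Cauchy--Schwarz inequality give
$$
|(X\mm Y^\sharp-X^\sharp\mm Y)g(\alpha)|^2\lesssim\mM(z,t)^2\,\omega(z,t),\qquad
\omega(z,t)=\int|\kappa|^2H_t(y_1-y_2)\,d\gamma .
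$$
It suffices to prove that $\omega\,dz\,dt/t$ is a Carleson measure on
$\R^2\times(0,\infty)$.

\emph{Localisation.} Let $z$ lie in a square of side $R$, and $t\le R$. Outside a
concentric disc of radius $CR$, replace $a$ and $b$ by $0$, and $A_{\nu\nu}$ by $I$.
For $C$ large, Gaussian decay shows that this changes $\omega$ by $O(t/R)$, which is
harmless. Taking matrix entries, we may suppose that $a,b,\mm$ are scalar. It
remains to show that
$$
\int_0^\infty I(t)\,\frac{dt}t\lesssim R^2,\qquad\text{where }\
I(t)=\int|\kappa|^2H_t(y_1-y_2)\,d\alpha\,d\gamma\,ds .
$$

\emph{Telescoping.} Expand $|\kappa|^2$ as an integral in $\beta,\beta'$. For fixed
$\beta,\beta'$ put
$$
\mA(\alpha)=a(\alpha,\beta)\overline{a(\alpha,\beta')},\qquad
\mB(\gamma)=b(\beta,\gamma)\overline{b(\beta',\gamma)},\qquad
M(s,t)=\mm(\beta)\overline{\mm(\beta')} .
$$
Let $u=\beta-\beta'$, $\bar\beta=(\beta+\beta')/2$ and $r_j=y_j-\bar\beta$. Then
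$$
G_t(\beta-\beta_0)\,G_t(\beta'-\beta_0)\,H_t(y_1-y_2)=n_t(u)\,N_t(r_1,r_2),
$$
where $n_t$ and $N_t$ are dilates of nondegenerate centred Gaussian densities on $\R$
and $\R^2$. On this product,
$\partial_\beta\partial_{\beta'}=\frac14(\partial_{r_1}+\partial_{r_2})^2-\partial_u^2$,
and $t^2n_t''=\varsigma\,t\partial_tn_t$ for a constant $\varsigma>0$. Define
$$
Z=\int\mA(\alpha)\mB(\gamma)M(s,t)\,N_t(r_1,r_2)\,d\alpha\,d\gamma\,ds,
$$
and define $Z_1$ in the same way with
$\frac14t^2(\partial_{r_1}+\partial_{r_2})^2N_t$ in place of $N_t$. We obtain
\begin{equation}\label{eq:tele}
I(t)=-\varsigma\,t\partial_t\iint n_tZ\,d\beta\,d\beta'
+\iint n_t\,(Z_1+\varsigma\,t\partial_tZ)\,d\beta\,d\beta' .
\end{equation}
Since $\iint N_t\,d\gamma\,ds=1/|c|$, we have
$|\iint n_tZ|\lesssim\|a\|_2^2\lesssim R^2$. This controls the integral in $dt/t$ of
the first term.

For the second term, write $N_t=N_t^0*(\phi_{\epsilon t}\otimes\phi_{\epsilon t})$,
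with $\epsilon>0$ small and $N^0_t$ a Gaussian density. Put
$\mA_t=\phi_{\epsilon t}*\mA$ and $\mB_t=\phi_{\epsilon t}*\mB$. Then $Z$ is an
average over $\sigma_1,\sigma_2$ of
$$
\int\mA_t(\sigma_1-cs)\,\mB_t(\sigma_2+c's)\,M(s,t)\,ds .
$$
Now $t\partial_tN_t$ is a combination of second derivatives $t^2\partial^2N_t$, and
$t\partial_td_\nu=\ddot d_\nu$. So $Z_1$ and $t\partial_tZ$ are sums of such
averages, each containing two derivatives, falling on $\mA_t$, $\mB_t$ or $d_\nu$.
When both fall on the same factor, we integrate by parts once in $s$, using
$c,c'\neq0$. All undifferentiated factors are bounded, so
\begin{equation}\label{eq:Z}
|Z_1|+|t\partial_tZ|\lesssim\|t\mA_t'\|_2^2+\|t\mB_t'\|_2^2
+\|\dot d_\nu(\cdot,t,\beta)\|_2^2+\|\dot d_\nu(\cdot,t,\beta')\|_2^2 .
\end{equation}
Integrated against $n_t\,d\beta\,d\beta'\,dt/t$, the last two terms give
$O(\|A_{\nu\nu}-I\|_2^2)=O(R^2)$ by Plancherel's theorem.

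\emph{The box estimate.} Let $\psi_t=\phi_{\epsilon t}*\phi_{\epsilon t}$ and
$$
\Omega(t)=\iint n_t\|\mA_t\|_2^2\,d\beta\,d\beta'
=\int_{\R^4}a(\alpha,\beta)\overline{a(\alpha,\beta')}\,
\overline{a(\alpha',\beta)}a(\alpha',\beta')\,
n_t(\beta-\beta')\,\psi_t(\alpha-\alpha') .
$$
Then $0\le\Omega\le\|a\|_4^4\lesssim R^2$. In $-t\Omega'(t)$, the term in which
$\psi_t$ is differentiated equals $2\epsilon^2\iint n_t\|t\mA_t'\|_2^2$. The term in
which $n_t$ is differentiated is nonnegative. Indeed $-t\partial_tn_t$ has
nonnegative Fourier transform, and for fixed $\alpha,\alpha'$ its quadratic form is
evaluated at $\beta\mapsto a(\alpha,\beta)\overline{a(\alpha',\beta)}$. Hence
$\iiint n_t\|t\mA_t'\|_2^2\,d\beta\,d\beta'\,dt/t\lesssim R^2$, and the same holds
for $\mB$. With \eqref{eq:tele} and \eqref{eq:Z}, this proves the lemma.
\end{proof}

Repeated application of the lemma gives, for words $W_1,W_2$ of positive length,
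\begin{equation}\label{eq:move}
W_1^\sharp W_2\,g\equiv W_1W_2^\sharp\,g,\qquad g\text{ tame}.
\end{equation}

\subsection{The estimate for words}
The family $f_{s,t}$ itself is not tame. We get around this by bounding short words
in terms of long ones.

\begin{lem}\label{lem:words}
For every word $W$ of positive length, $W^\sharp f\equiv0$.
\end{lem}

\begin{proof}
Fix a finite set of letters and multipliers, closed under adjoints and containing
the identities and the factors of $W$. Restrict $t$ to a compact subinterval of
$(0,\infty)$; no constant will depend on it. Let $S_0=\|f\|$. Let $S_L$ be the
maximum of $S_0$ and of all $\bb{X_1^\sharp\mm_1\cdots X_\ell\mm_\ell f}$ with
$1\le\ell\le L$ and factors from this set. These numbers are finite. For $\ell\ge3$
the family $\mm_2X_3\cdots f$ is tame, so Lemma~\ref{lem:move} gives
\begin{equation}\label{eq:long}
S_L\lesssim S_{L-1},\qquad L\ge3 .
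\end{equation}

Let $w=X_1\mm_1\cdots X_L\mm_Lf$ with $L\ge1$. An integration by parts in $s$ yields
$$
\int\|\dot w\|^2\,ds=-\tfrac12\,t\partial_t\int\|w\|^2\,ds
+\re\int(t\partial_tw-\ddot w,\,w)\,ds .
$$
The first term on the right contributes $O(S_0^2)$ to $\bb{\dot w}^2$. Since the
letters, $f$ and the $d_\nu$ solve the heat equation, $t\partial_tw-\ddot w$ consists
of terms of two kinds.

In the first kind, a multiplier is replaced by
$-\Phi''(d_\nu)(\dot d_\nu,\dot d_\nu)$. Moving the factors on its left onto $w$ by
duality, and applying \eqref{eq:mdot} twice, we get a contribution $O(S_0^2)$.

The second kind is $-2\,W_1\dot F_1W_2\dot F_2W_3$, where $F_1,F_2$ are two distinct
factors of $w$, and $F_2$ may be $f$. Its contribution is at most a constant times
$\bb{\dot F_2W_3}\,\bb{\dot F_1^*W_1^*w}$. The first of these norms is
$\lesssim S_{L-1}$, because $F_2$ is not $X_1$. The second is $\lesssim S_{2L}$. Here
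\eqref{eq:mdot} is used when the dotted factor is a multiplier.

Thus $\bb{\dot w}^2\lesssim S_{L-1}S_{2L}$. By the Leibniz rule, $\dot w$ differs
from $\dot X_1\mm_1\cdots f$ by terms of norm $O(S_{L-1})$. Therefore
$$
S_L^2\lesssim S_{L-1}S_{2L}.
$$
For $L=2$, this and \eqref{eq:long} give $S_2\lesssim S_1$. For $L=1$ we then get
$S_1\lesssim S_0$. By \eqref{eq:long}, $S_L\lesssim S_0$ for each $L$.
\end{proof}

\subsection{Inverting the averaged coefficients}
From now on $Y$ is the letter with coefficient $I$ from block $*$ to block $0$. It
is a Gaussian convolution followed by a translation. So $\|Y\|\le1$,
$t\partial_\alpha Y=Y^\sharp$ and $t\partial_\alpha Y^*=(Y^*)^\sharp$. Put
$E=\diag(Y,I,\dots,I)$ and
$$
\MM=E^*A_{s,t}E+I-E^*E,\qquad y=\MM^{-1}E^*f_{s,t},\qquad h=Ey .
$$
The operator $\MM$ is strictly accretive, uniformly in $(s,t)$. We have
$\MM=\MM_d+\MM_o$, where $\MM_d=\diag(I,d_1,\dots,d_p)$ and the nonzero entries of
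$\MM_o$ are words of positive length; the first entry is $Y^*(d_0-I)Y$. Let
$$
K=-\MM_d^{-1}\MM_o,\qquad y^0=\MM_d^{-1}E^*f_{s,t},\qquad r=y-y^0 .
$$
Then $\MM r=-\MM_oy^0$ and $r=Ky^0+Kr$.

We claim that $r$ is tame. Fix $t$ and $z_0=(s,x_0)$, and let
$\rho=e^{-\epsilon|x-x_0|/t}$, where $x=\alpha+v_\nu s$ on block $\nu$. By
\eqref{eq:letter} and Schur's test, $\|\rho\MM\rho^{-1}-\MM\|\lesssim\epsilon$. So
$\rho\MM\rho^{-1}$ is strictly accretive for small $\epsilon$. As $\MM_oy^0$ is tame,
$$
\|\rho r\|\lesssim\|\rho\MM_oy^0\|\lesssim t^{1/2}\mM(z_0,t).
$$
The kernel of $K$ has Gaussian bounds, so at $z_0$ we have
$|Kr|\lesssim t^{-1/2}\|\rho r\|\lesssim\mM(z_0,t)$. Since $Ky^0$ is tame, the claim
follows.

Define $K^\sharp$ entrywise. By Lemma~\ref{lem:words} and \eqref{eq:move},
$$
K^\sharp r=K^\sharp Ky^0+K^\sharp Kr\equiv KK^\sharp r .
$$
But $(I-K)^{-1}=\MM^{-1}\MM_d$ is uniformly bounded. Hence $K^\sharp r\equiv0$. For
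any word $W$ of positive length, acting on a block of $y$, it follows that
\begin{equation}\label{eq:Wy}
W^\sharp y=W^\sharp(y^0+Ky^0)+W^\sharp Kr\equiv WK^\sharp r\equiv0 .
\end{equation}
By \eqref{eq:mdot}, \eqref{eq:Wy}, Lemma~\ref{lem:words} and the Leibniz rule,
$\dot Wy\equiv0$ and $t\partial_s(Wf)\equiv0$ for all words $W$. Therefore
$\MM\dot y=t\partial_s(E^*f_{s,t})-\dot\MM y\equiv0$, so $\dot y\equiv0$. We conclude
that
\begin{equation}\label{eq:h1}
\dot h\equiv0,\qquad t\partial_\alpha h_0=Y^\sharp y_*\equiv0 .
\end{equation}

The first row of the equation for $y$ reads $y_*=Y^*(f_{s,t}-A_{s,t}h+h)_0$. So
$t\partial_\alpha y_*\equiv0$, by \eqref{eq:Wy} and Lemma~\ref{lem:words}.
Plancherel's theorem gives $\|(I-Y^*Y)y_*\|\lesssim\|t\partial_\alpha y_*\|$, whence
\begin{equation}\label{eq:h2}
E^*(f_{s,t}-A_{s,t}h)=(I-E^*E)y\equiv0 .
\end{equation}

Finally define $u_t\in\mH$ by $u_t(\tau)=A(\tau)h_{\tau,t}$. Then
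$Bu_t=h_{\cdot,t}$, and \eqref{eq:h1} says that $\tn{t\Lambda Bu_t}\lesssim\|f\|$.
This controls the first term of $e(t)$ in Lemma~\ref{lem:crit}. For the second, the
symbols of the Gaussian convolutions are bounded below where $t\Lambda\le2$, so
$$
\|\one_{[0,2]}(t\Lambda)(f-u_t)\|^2\lesssim
\int\big\|E^*\big(\phi_t*(f-u_t)\big)(s)\big\|^2\,ds ,
$$
the convolution being in $\tau$. Moreover
$$
\big(\phi_t*(f-u_t)\big)(s)=f_{s,t}-A_{s,t}h_{s,t}
-\int\phi_t(s-\tau)A(\tau)(h_{\tau,t}-h_{s,t})\,d\tau .
$$
By Minkowski's inequality, the norm of the last integral in $L^2(ds\,d\alpha)$ is at
most a constant times that of $\dot h$. So \eqref{eq:h1} and \eqref{eq:h2} give
$\|e\|_{L^2(dt/t)}\lesssim\|f\|$. Lemma~\ref{lem:crit} now yields \eqref{eq:QE2}.
\qed

\section{Historical comments}\label{sec:hist}

The estimate \eqref{eq:QE} for coercive first order $D$ is due to Axelsson, Keith
and McIntosh \cite{AKM}, and rests on the solution of the Kato conjecture
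\cite{AHLMT}. The proof of Proposition~\ref{prop:Tb} follows the scheme of these
papers, as presented in \cite{AAM}. Our finite net of test functions is a
rearrangement of the conical decomposition of \cite{HLM,AHMT}. The idea of raising
the order to gain better bounds occurs, by way of interpolation, in \cite{AT,AHMT}.
Lemma~\ref{lem:crit} is an elementary relative of the interpolation criteria of
\cite{AMN}. In \cite{HT,Ha} nonlocality is met instead with nonlocal Caccioppoli
inequalities. The parabolic and kinetic square root theorems \cite{AEN,Ny} also
concern non-elliptic operators, but there the energy controls a fractional
derivative in every direction, which is not so in Theorem~\ref{th:plane}(ii).

Inverting averaged coefficients goes back to the work of Coifman, Jones and Semmes
on the Cauchy integral \cite{CJS}. For $D=-i\diag(\partial_1,\partial_2)$, the linear
estimate \eqref{eq:para}, with matrix $\mu$, is a square function form of the twisted
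paraproduct, which was bounded by Kova\v c \cite{Ko}. The box estimate in
Lemma~\ref{lem:move} is his telescoping argument, in the Gaussian form due to Durcik
\cite{Du}. Without the multiplier $\mm$, the Carleson estimate in that lemma is a
variant of the bilinear square function estimate of Durcik, Kova\v c, \v Skreb and
Thiele \cite{DKST}. What we add is the passage from such multilinear bounds to the
full nonlinear estimate, through \eqref{eq:move}, Lemma~\ref{lem:words} and the
equation for $K^\sharp r$.

The tree in Proposition~\ref{prop:fail} is the Nikishin--Ul'yanov rearrangement of
the Haar system. It was combined with modulations by Karagulyan \cite{Kar}, in his
study of maximal directional Hilbert transforms. Conjugating by exponentials, as we
do next, is a classical way of obtaining decay of resolvents.

\section{Off-diagonal bounds}\label{sec:OD}

\begin{prop}\label{prop:OD}
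Assume {\rm (A1--4)}, and let $N$ be a positive integer. Suppose that $D$ is a
differential operator, or that $D=\Pi|\nabla|^k$ with $k\ge N+2$. Then
$(I\pm it^kDB)^{-1}$ and $(I\pm it^kBD)^{-1}$ have decay of order $N$.
\end{prop}

\begin{proof}
By scaling, taking adjoints and changing the sign of $D$, it is enough to treat
$R=(I+iDB)^{-1}$ at $t=1$. Let $U=(I+iD)^{-1}$.

The symbol $U(\xi)$ has bounded derivatives up to order $N+1$. Near the origin this
follows from either assumption on $D$. For $|\xi|\ge1$, let $D^+(\xi)$ be the inverse
of $D(\xi)$ on its range, extended by $0$ on its kernel. By (A2), $\Pi(\xi)$ and
$D^+(\xi)$ are smooth and homogeneous of degrees $0$ and $-k$. The formula
$U=I-\Pi+D^+(D^++i)^{-1}$ then gives the bounds.

Consider the bounded operator $V=U+(I-U)B$. It equals $U(I+iDB)$ on $\dom(DB)$, so
$VR=U$. Using $I-U=(I-U)\Pi$, we find
$$
V(I-R)T^{-1}\Pi=(I-U)BT^{-1}\Pi=I-U .
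$$
Thus $R+(I-R)T^{-1}\Pi$ is a bounded right inverse of $V$. If $Vu=0$, then
$Bu=U(Bu-u)\in\dom(D)$, so $(I+iDB)u=0$ and $u=0$. Hence $V$ is invertible and
$R=V^{-1}U$.

Write $X^\eta=e^{-i\eta\cdot x}Xe^{i\eta\cdot x}$. By (A4), $B^\eta=B$. So
$$
R^\eta=(U^\eta+(I-U^\eta)B)^{-1}U^\eta ,
$$
where $U^\eta$ has symbol $U(\cdot+\eta)$, and the inverse has norm $\|V^{-1}\|$.
Therefore $\eta\mapsto R^\eta$ has bounded derivatives up to order $N$ in operator
norm.

Let $d=\dist(E,F)\ge1$. Take a Schwartz function $\varphi$ with $\widehat\varphi$
supported in the open unit ball and equal to $1$ near $0$. The distribution kernel
of $R'=\int R^{\eta/d}\varphi(\eta)\,d\eta$ is that of $R$ multiplied by
$\widehat\varphi((x-y)/d)$, so $\one_ER'\one_F=0$. Since $\int\varphi=1$ and the
other moments of $\varphi$ vanish, Taylor's formula gives
$\|R-R'\|\lesssim d^{-N}$. For $d<1$, the uniform bound on $R$ suffices.
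\end{proof}

\end{document}
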